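# Tame homotopy types of products

Claude

*Autonomous unpublished manuscript*

**Abstract.** In characteristic $p$, the étale homotopy type does not preserve products of nonproper varieties. We prove that the profinite *tame* homotopy type of Hübner and Schmidt preserves products of arbitrary schemes of finite type over an algebraically closed field. We also prove finiteness, homotopy invariance, and purity for tame cohomology with $p$-torsion coefficients. None of these results assumes resolution of singularities.

## 0 Introduction

Fix an algebraically closed field $k$ of characteristic $p>0$. The étale homotopy type of $k$-schemes does not preserve products: the cover $z^p-z=xy$ of $\mathbb A^2$ is nontrivial, but splits over both axes. The known Künneth formulas avoid this by taking a factor to be proper or by completing away from $p$ [Ch; HHW, §4]. Hübner and Schmidt introduced the *tame site* $(X/k)_t$ to remove such pathologies [Hü; HS]. Write $H^*_t(X,-)$ for its cohomology and $\widehat\Pi^t(X)$ for its profinite homotopy type.

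To our knowledge, the basic expected properties of this theory at the prime $p$ have so far been conditional. Hübner and Schmidt prove purity and homotopy invariance for regular schemes assuming resolution of singularities. Finiteness for smooth varieties follows under the same assumption. For products, the closest result we know is the Künneth formula for tame fundamental groups of smooth varieties that have normal crossings compactifications [Or].

We prove these properties unconditionally, in every dimension. The first result is the Künneth formula, with no hypothesis of smoothness or properness.

**0.1 Theorem** (Theorem 3.8). *Let $X$ and $Y$ be schemes of finite type over $k$. The natural map of profinite spaces*
$$\widehat\Pi^t(X\times Y)\to\widehat\Pi^t(X)\times\widehat\Pi^t(Y)$$
*is an equivalence.*

The second concerns tame cohomology.

**0.2 Theorem** (Corollaries 3.2, 3.9 and 3.10). *Let $X$ be a variety over $k$, and let $L$ be a finite locally constant abelian sheaf on $(X/k)_t$.*

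1. *(Finiteness) Each group $H^q_t(X,L)$ is finite.*
2. *(Homotopy invariance) The map $H^*_t(X,L)\to H^*_t(X\times\mathbb A^1,L)$ is an isomorphism.*
3. *(Purity) If $X$ is smooth and $U\subset X$ is a dense open, then $H^*_t(X,\mathbb F_p)\to H^*_t(U,\mathbb F_p)$ is an isomorphism.*

**0.3 Remark.** Parts (1) and (2) allow arbitrary singularities. The conditional theorems of [Hü; HS] allow more general base schemes, which we do not treat.

**0.4 Proof Strategy.** We follow the method by which Haine shows that profinite completion preserves products of étale homotopy types [Ha]. Finite colimits and geometric realizations are universal in profinite spaces. A product formula therefore passes from a class of building blocks to everything assembled from them by such colimits.

Haine's building blocks are profinite sets. Ours are quotients of smooth varieties by finite groups. We show that de Jong's theorem assembles every tame homotopy type from these. Alterations alone would not do, since tameness does not descend along wild covers.

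It remains to treat the building blocks. Tame $\mathbb F_p$-cohomology is the colimit of the étale cohomology of all compactifications, so we must control blowups without resolving them. For smooth varieties we do this one coordinate at a time, reducing to the projective line over a valuation ring. This induction is in the spirit of van der Put's work on polydiscs [vdP].

We pass to finite quotients, including wild ones, by Smith theory. The topological model is Floyd's theorem that a finite quotient of an acyclic space is acyclic [Br, Chapter III]. Related results on quotient singularities are due to Kerz–Saito, for dual complexes [KS], and to Chatzistamatiou–Rülling, for Witt vector cohomology with $p$ inverted [CR].

**0.5 Linear Overview.** Section 1 proves the form of Smith theory that we need. Section 2 proves purity and blowup descent for the cohomology of compactifications. Section 3 proves Theorems 0.1 and 0.2. Appendix A identifies tame cohomology with the cohomology of compactifications.

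**0.6 Conventions.** All schemes are quasicompact and quasiseparated over $k$. A *variety* is a reduced separated $k$-scheme of finite type. We write $R\Gamma(Y)$ for étale cohomology with $\mathbb F_p$-coefficients. For $Y$ proper over a separably closed field, it vanishes in degrees above $\dim Y$.

## 1 Acyclic maps and finite quotients

This section shows that acyclicity of a map survives passage to the quotient by a finite group. We need this for cofiltered systems of schemes, so we begin with their cohomology.

**1.1 Notation.** For a pro-scheme $\mathcal Y=\{Y_i\}$, put $R\Gamma(\mathcal Y)=\operatorname{colim}R\Gamma(Y_i)$. Call $\mathcal Y$ *acyclic* if $\mathbb F_p\to R\Gamma(\mathcal Y)$ is an equivalence. A *point* of $\mathcal Y$ is an element of $\lim|Y_i|$, and its *local ring* is the colimit of the local rings of its images. A *geometric point* is a compatible system of maps $\operatorname{Spec}\Omega\to Y_i$, with $\Omega$ an algebraically closed field.

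**1.2 Definition.** A map $\mathcal W\to\mathcal Y$ is *proper* if it is represented by a system of proper maps $W_i\to Y_i$. It is *acyclic* if, in addition, the fiber $\mathcal W_y=\{W_i\times_{Y_i}y\}$ over each geometric point $y$ is acyclic.

**1.3 Lemma.**

1. *Consider a commutative square of pro-schemes proper over $\mathcal Y$. If $R\Gamma$ takes each of its geometric fibers to a cartesian square, then $R\Gamma$ takes the square itself to a cartesian square.*
2. *An acyclic map induces an equivalence on $R\Gamma$.*
3. *Acyclic maps are stable under base change and composition.*

*Proof.* For (1), let $C_i$ be the total fiber of the square of direct images of $\mathbb F_p$ on $Y_i$. These complexes are uniformly bounded below. They define a complex $C$ on the limit of the étale topoi of the $Y_i$, with cohomology $\operatorname{colim}H^*(Y_i,C_i)$ [SGA4, VI §8]. The limit topos is coherent, so it has enough points [SGA4, VI §9], and these come from geometric points of $\mathcal Y$. By proper base change and the hypothesis, all stalks of $C$ vanish.

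The same argument, with a map in place of a square, gives (2). Stability under base change is clear. For composition, apply (2) to the map between the fibers over a geometric point of the final target. ∎

**1.4 Lemma.** *Let $\mathcal E=\{E_i\}$ be a system of noetherian schemes, and let $E_i'\subset E_i$ be compatible closed subschemes. If every point of $\mathcal E$ lies in $\mathcal E'=\{E'_i\}$, then $R\Gamma(\mathcal E)\simeq R\Gamma(\mathcal E')$.*

*Proof.* Fix $i$. The preimages of $E_i\smallsetminus E_i'$ form a cofiltered system of spectral spaces with empty limit, so one of them is empty. Hence some $(E_j)_{\mathrm{red}}\to E_i$ factors through $E'_i$, and the two reduced pro-schemes are isomorphic. ∎

Next comes the analogue of Floyd's theorem.

**1.5 Proposition.** *Let a finite group $I$ act compatibly on a system $\mathcal E=\{E_i\}$ of projective schemes of dimension at most $d$ over an algebraically closed field. If $\mathcal E$ is acyclic, then so is $\mathcal E/I=\{E_i/I\}$.*

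*Proof.* Let $M_i$ be the direct image of $\mathbb F_p$ along $E_i\to E_i/I$. Its stalks are the functions on orbits, and $M_i^I=\mathbb F_p$.

First suppose that $I$ has order $p$. The fixed locus $F_i\subset E_i$ maps by a universal homeomorphism onto a closed subset of $E_i/I$. The stalks of $M_i$ are $\mathbb F_p$ on this subset and $\mathbb F_p[I]$ elsewhere. Checking on stalks and passing to the colimit gives a cartesian square
$$\begin{array}{ccc}
R\Gamma(\mathcal E/I)&\longrightarrow&R\Gamma(I,R\Gamma(\mathcal E))\\
\downarrow&&\downarrow\\
R\Gamma(\mathcal F)&\longrightarrow&R\Gamma(I,R\Gamma(\mathcal F)),
\end{array}$$
where $\mathcal F=\{F_i\}$ has the trivial action. The left column vanishes in degrees above $d$. Since $\mathcal E$ is acyclic, for $n>d+1$ we obtain
$$H^n(I,\mathbb F_p)\cong\bigoplus_{a=0}^d H^a(\mathcal F)\otimes H^{n-a}(I,\mathbb F_p).$$
Each $H^m(I,\mathbb F_p)$ is one-dimensional, so the unital ring $H^*(\mathcal F)$ is one-dimensional. Thus $\mathcal F$ is acyclic and the right vertical map is an equivalence. So is the left one, which proves this case.

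The case of a $p$-group follows by induction, using a central subgroup of order $p$.

In general, let $P\subset I$ be a Sylow $p$-subgroup. The composite of the inclusion $M_i^I\to M_i^P$ with the sum over $I/P$ is multiplication by the unit $[I:P]$. Hence $H^*(\mathcal E/I)$ embeds as a unital subring of $H^*(\mathcal E/P)=\mathbb F_p$. ∎

**1.6 Corollary.** *Let a finite group $G$ act on a system of maps $W_i\to Y_i$ between projective varieties of bounded dimension. If $\mathcal W\to\mathcal Y$ is acyclic, then so is $\mathcal W/G\to\mathcal Y/G$.*

*Proof.* A geometric point $z$ of $\mathcal Y/G$ lifts to a geometric point $y$ of $\mathcal Y$, since a cofiltered limit of nonempty finite sets is nonempty. For large $i$, the stabilizer of the image of $y$ in $Y_i$ is a fixed subgroup $I$. The map $(W_i)_y/I\to(W_i/G)_z$ is finite and bijective on geometric points, so it is a universal homeomorphism. Now apply Proposition 1.5. ∎

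## 2 Cohomology of compactifications

We now study the system of all compactifications of a variety. The goal is to show that its cohomology is a birational invariant of finite quotients of smooth varieties (Theorem 2.10), and that it satisfies descent for blowups (Proposition 2.13).

**2.1 Recollection.** A *modification* of an integral scheme $Y$ is a proper birational map $W\to Y$ with $W$ integral. Write $\mathcal M(Y)$ for the pro-scheme of all modifications. Its local rings are valuation rings. We use the following consequences of Raynaud–Gruson flattening [RG, §5].

- Blowups in nonzero ideals of finite type are cofinal in $\mathcal M(Y)$. A modification that is an isomorphism over a quasicompact open $U$ is dominated by a blowup with center disjoint from $U$.
- If $Y'\to Y$ is étale and $Y'$ is integral, every modification of $Y'$ is dominated by the pullback of a modification of $Y$.

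**2.2 Definition.** A local domain $O$ is *$\mathbb F_p$-rational* if the geometric closed fiber of $\mathcal M(\operatorname{Spec}O)\to\operatorname{Spec}O$ is acyclic.

**2.3 Lemma.**

1. *Let $\mathcal Y=\{Y_i\}$ be a system of integral schemes with dominant transition maps. If all local rings of $\mathcal Y$ are $\mathbb F_p$-rational, then $\{\mathcal M(Y_i)\}\to\mathcal Y$ is acyclic.*
2. *A filtered union of $\mathbb F_p$-rational rings along local inclusions is $\mathbb F_p$-rational.*
3. *A normal local domain is $\mathbb F_p$-rational if and only if its strict henselization is.*

*Proof.* Let $y$ be a geometric point of a system as in (1), with local ring $O=\bigcup O_{Y_i,y}$. A finitely generated ideal of $O$ comes from an ideal of finite type on some $Y_i$. Its Rees algebra is the union of the corresponding Rees algebras over the rings $O_{Y_j,y}$. So the fiber of $\{\mathcal M(Y_i)\}$ over $y$ has the same cohomology as the geometric closed fiber of $\mathcal M(\operatorname{Spec}O)$. This proves (1) and (2).

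For (3), the strict henselization $O^{sh}$ is a domain, and modifications of $O$ pull back to modifications of $O^{sh}$. These pullbacks are cofinal by Recollection 2.1. ∎

**2.4 Proposition.** *Let $V$ be a valuation ring containing $k$. Every local ring of $\mathbb A^n_V$ is $\mathbb F_p$-rational.*

*Proof.* The case $n=0$ is clear. For $n=1$, we work with $\mathbb P^1_V$, which is normal. By Lemma 2.3(3), we may assume that $V$ is strictly henselian and consider only points $y$ of the closed fiber $\mathbb P^1_s$. Put $K=\operatorname{Frac}V$, and let $f\colon W\to\mathbb P^1_V$ be a modification.

The pullback of $W$ to the strict henselization at $y$ is integral, so the geometric fiber $W_y$ is connected by proper base change. The scheme $W$ is flat and of finite type over $V$, with generic fiber $\mathbb P^1_K$. Hence $\dim W_s=1$, and $H^q(W_y)=0$ for $q\geq2$. It remains to kill $H^1(W_y)$ by a further modification.

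The local ring of $\mathbb P^1_V$ at the generic point of $\mathbb P^1_s$ is a valuation ring. So $W_s\to\mathbb P^1_s$ is an isomorphism away from finitely many closed points. The Leray spectral sequence gives an exact sequence
$$H^1(W_s)\to\bigoplus_y H^1(W_y)\to H^2(\mathbb P^1_s)=0.$$
By proper base change, every class in $H^1(W_y)$ therefore comes from a $\mathbb Z/p$-torsor $T\to W$.

Choose a section $\operatorname{Spec}V\to W$ using the valuative criterion. The torsor $T$ is trivial along it, because $V$ is strictly henselian. A torsor on $\mathbb P^1_K$ that is trivial at a rational point is trivial. Thus $T$ has a section over $\mathbb P^1_K$. The closure of this section is a finite modification of $W$ on which $T$ is trivial. This proves the case $n=1$.

For $n>1$, put $Y=\mathbb A^{n-1}_V$ and consider
$$\mathcal M(Y\times\mathbb A^1)\to\mathcal M(Y)\times\mathbb A^1\to Y\times\mathbb A^1.$$
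The local rings of the middle term are local rings of affine lines over valuation rings. So the first map is acyclic by the case $n=1$ and Lemma 2.3(1). The second is acyclic by induction and base change. Their composite is acyclic by Lemma 1.3. ∎

Compactifications give rise to slightly more general local rings.

**2.5 Notation.** Let $A$ be a local ring with maximal ideal $\mathfrak m$, and let $V$ be a valuation ring of its residue field $K$. Write $A_V\subset A$ for the preimage of $V$. This is a local ring, and $A$ is its localization at $\mathfrak m$. If $A$ is a normal domain, so is $A_V$.

**2.6 Lemma.**

1. *The henselization of $A_V$ along $\mathfrak m$ is $(A^h)_V$.*
2. *The ring $B=A\otimes_{A_V}(A_V)^{sh}$ is henselian local with residue field $\operatorname{Frac}V^{sh}$, and $(A_V)^{sh}=B_{V^{sh}}$.*

*Proof.* Let $C^+$ be either of the two henselizations, and put $C=A\otimes_{A_V}C^+$. By flatness, $C^+\subset C$ and $\mathfrak mC^+=\mathfrak mC$. The quotient $C^+/\mathfrak mC^+$ is $V$ or $V^{sh}$, respectively, and $C/\mathfrak mC$ is its fraction field.

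The pair $(C^+,\mathfrak mC^+)$ is henselian. This property depends only on the ideal as a nonunital ring [St, Tag 09XI], so $C$ is henselian local. In case (1), $C$ is also ind-étale over $A$ with residue field $K$. Hence $C=A^h$. ∎

**2.7 Proposition.** *Let $x$ be a point of a smooth variety $X$, and let $V\supset k$ be a valuation ring of $K=\kappa(x)$. Then $(O_{X,x})_V$ is $\mathbb F_p$-rational.*

*Proof.* Choose a regular system of parameters $t=(t_1,\dots,t_c)$ at $x$, and lifts $s$ of a separating transcendence basis of $K/k$. Then $(s,t)$ are étale coordinates at $x$. Hensel's lemma extends $k(s)\subset O^h_{X,x}$ to a copy of $K$, and identifies $O_{X,x}^h$ with the henselization of $A=K[t]_{(t)}$.

By Lemmas 2.6(1) and 2.3(3), it suffices to treat $A_V$. Clearing denominators shows that
$$A_V=\bigcup_{0\neq a\in V}V[t/a]_{(\mathfrak m_V,\,t/a)}.$$
This is a filtered union of local rings of $\mathbb A^c_V$ along local inclusions. Apply Proposition 2.4 and Lemma 2.3(2). ∎

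**2.8 Recollection** (Riemann–Zariski spaces). A *compactification* of a variety $X$ is a proper variety $\overline X$ containing $X$ as a dense open. Compactifications form a pro-scheme $\mathcal R(X)$, functorial in $X$.

For each point $\xi$ of $\mathcal R(X)$, there are a point $x\in X$ and a valuation ring $V\supset k$ of $\kappa(x)$ such that
$$O_\xi=(O_{X,x})_V,\qquad X\times_{\overline X}\operatorname{Spec}O_\xi=\operatorname{Spec}O_{X,x}$$
[Te, Proposition 2.2.1]. We call $x$ the *support* of $\xi$. The point $\xi$ is the system of centers of $V$, and its residue field is that of $V$.

**2.9 Definition.** A variety is *quotient-smooth* if it has the form $X'/G$, with $X'$ smooth and quasiprojective and $G$ finite. The order of $G$ may be divisible by $p$.

Quotient-smooth varieties are normal. They are stable under products. They are also stable under passage to opens and finite étale covers, because finite quotients commute with flat base change.

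**2.10 Theorem.** *Let $X$ be smooth or quotient-smooth, and let $U\subset X$ be a dense open. Then $R\Gamma(\mathcal R(X))\to R\Gamma(\mathcal R(U))$ is an equivalence.*

*Proof.* We may assume that $X$ is connected, with function field $K$. Let $\mathcal R(K)$ be the system of all proper models of $K$. It suffices to show that $\mathcal R(K)\to\mathcal R(X)$ is acyclic, since the same statement then applies to $U$.

We have $\mathcal R(K)=\{\mathcal M(\overline X)\}_{\overline X}$. For smooth $X$, the claim follows from Recollection 2.8, Proposition 2.7, and Lemma 2.3(1).

Now let $X=X'/G$. We may assume that $X'$ is connected, with function field $K'$. Projective $G$-equivariant compactifications are cofinal in $\mathcal R(X')$: dominate a given compactification by a projective one, and take the closure of $X'$ in the product of its translates. Their quotients are cofinal in $\mathcal R(X)$, since an extension of $X'\to X$ to such a compactification is $G$-invariant by density. The same statements hold for models of $K'$ and $K$.

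Thus $\mathcal R(K)\to\mathcal R(X)$ is the quotient by $G$ of the acyclic map $\mathcal R(K')\to\mathcal R(X')$. Apply Corollary 1.6. ∎

**2.11 Warning.** Normality would not suffice. The projective cone over an ordinary elliptic curve has $H^1(-,\mathbb F_p)=0$, but its blowup at the vertex does not.

We turn to descent.

**2.12 Definition.** A *blowup square* consists of a proper map of varieties $\pi\colon X'\to X$, a closed subvariety $Z\subset X$, and $E=\pi^{-1}(Z)_{\mathrm{red}}$, such that $\pi$ is a universal homeomorphism over $X\smallsetminus Z$. We allow $Z=\varnothing$.

**2.13 Proposition.** *The functor $R\Gamma(\mathcal R(-))$ takes blowup squares to cartesian squares.*

*Proof.* We need two observations about supports.

First, $\mathcal R(Z)$ is the system of closures $\overline Z\subset\overline X$. Indeed, an ideal on $\overline Z$ cosupported in the boundary lifts to an ideal on $\overline X$ cosupported in the boundary. So these closures are cofinal by Recollection 2.1.

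A point $\xi$ of $\mathcal R(X)$ lies in $\mathcal R(Z)$ exactly when its support $x$ lies in $Z$. If $x\in Z$, this holds because $\xi$ is a specialization of $x$. If $x\notin Z$, then $Z\times_{\overline X}\operatorname{Spec}O_\xi$ is empty, so $Z$ misses a neighborhood of $\xi$ in some $\overline X$. The same statements apply to $E\subset X'$.

Second, suppose that a point $\xi'$ of $\mathcal R(X')$ with support $x'$ maps to $\xi$. We claim that $\pi(x')=x$. Properness of $\pi$ gives $X'=X\times_{\overline X}\overline{X'}$ for compatible compactifications. Hence $O_{X',x'}=S^{-1}O_{\xi'}$, where $S=O_\xi\smallsetminus\mathfrak m_x$. If some $a\in\mathfrak m_x$ were invertible in this ring, we would have $(a/s)b=1$ for some $s\in S$ and $b\in O_{\xi'}$. This is impossible, since $a/s\in\mathfrak m_x$ and $O_\xi\to O_{\xi'}$ is local.

By Lemma 1.3(1), we can check the proposition over a geometric point above $\xi$.

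If $x\in Z$, the fiber of $\mathcal R(Z)$ is a point. By the two observations, every point of the fiber of $\mathcal R(X')$ lies in $\mathcal R(E)$. Lemma 1.4 shows that these two fibers have the same cohomology.

If $x\notin Z$, the fibers of $\mathcal R(Z)$ and $\mathcal R(E)$ are empty. There is a unique $x'$ over $x$, and $\kappa(x')/\kappa(x)$ is purely inseparable. So the valuation ring of $\xi$ extends uniquely to $\kappa(x')$. Its center is the only point of $\mathcal R(X')$ over $\xi$, and the residue extension is purely inseparable. The geometric fiber of $\mathcal R(X')$ therefore has a single point, which is rational. It is acyclic by Lemma 1.4. ∎

## 3 Tame homotopy types of products

We first translate Section 2 into statements about the tame site. We then prove the Künneth formula for quotient-smooth varieties, and extend it by colimits.

**3.1 Recollection** [HS]. The site $(X/k)_t$ consists of the étale $X$-schemes. A family $\{U_i\to U\}$ covers if every pair consisting of a point $u\in U$ and a valuation ring $V\supset k$ of $\kappa(u)$ lifts to some $U_i$ with tamely ramified extension. Here *tamely ramified* means that the extension of strict henselizations has degree prime to $p$. The site is insensitive to nilpotents, and Nisnevich covers are covers.

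We define $\widehat\Pi^t(X)$ to be the profinite shape of the $\infty$-topos of sheaves on this site. It has the same finite local systems, with the same cohomology. We use three comparisons.

- (T1) Finite locally constant sheaves correspond to *tame covers*: finite étale covers that are tamely ramified at all pairs $(x,V)$ [HS].
- (T2) For a prime $\ell\neq p$, we have $H_t^*(X,\mathbb F_\ell)\cong H^*_{\text{ét}}(X,\mathbb F_\ell)$ [HS].
- (T3) For a variety $X$, we have $H^*_t(X,\mathbb F_p)\cong H^*(\mathcal R(X))$, naturally and multiplicatively (Proposition A.2).

Theorem 2.10 and (T3) give purity.

**3.2 Corollary.** *If $X$ is smooth or quotient-smooth and $U\subset X$ is a dense open, then $H^*_t(X,\mathbb F_p)\cong H^*_t(U,\mathbb F_p)$.*

**3.3 Recollection.** We need two facts about profinite spaces.

1. A map of connected profinite spaces is an equivalence if it is an isomorphism on $\pi_1$ and induces isomorphisms on $H^*(-,\mathbb F_\ell)$, for all primes $\ell$, over a cofinal family of connected finite covers of the target. This follows from [AM, Theorem 4.3] and the Hochschild–Serre spectral sequence.
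2. Finite colimits and geometric realizations are universal in profinite spaces. In particular, geometric realizations preserve finite products [Ha, Corollaries 1.18 and 1.20].

**3.4 Recollection** [dJ, Theorem 7.3]. Let $X$ be an irreducible variety. There are a smooth connected projective variety $\overline X_1$ with an action of a finite group $G$, a $G$-stable open $X_1$ whose complement is a strict normal crossings divisor, and a $G$-invariant alteration $X_1\to X$, such that $k(X_1)^G/k(X)$ is purely inseparable.

The proper map $X_1/G\to X$ is then a universal homeomorphism over a dense open. Applying this to all irreducible components, we see that every nonempty variety $X$ lies in a blowup square with $X'$ quotient-smooth and $\dim Z,\dim E<\dim X$.

**3.5 Proposition.** *The functor $\widehat\Pi^t$ takes blowup squares to pushouts of profinite spaces.*

*Proof.* Let $P$ be the pushout of $\widehat\Pi^t(X')\leftarrow\widehat\Pi^t(E)\to\widehat\Pi^t(Z)$. A finite cover of $P$ consists of tame covers of $X'$ and $Z$ together with an isomorphism over $E$.

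Finite étale covers satisfy descent along proper surjections [SGA1, IX 4.12]. The scheme $X'\times_XX'$ is the union of the diagonal and $E\times_ZE$, as a set. Hence these data glue uniquely to a finite étale cover of $X$. The glued cover is tame: every point of $X$ either lies in $Z$ or has a preimage in $X'$ with purely inseparable residue extension, and such extensions do not affect tameness. So $P\to\widehat\Pi^t(X)$ induces an equivalence on finite covers.

Pulling back to a tame cover of $X$ gives another blowup square. By universality, it also gives the pushout presentation of the corresponding cover of $P$. By Recollection 3.3(1), it remains to see that $\mathbb F_\ell$-cohomology takes blowup squares to cartesian squares. For $\ell\neq p$, this follows from (T2) and proper base change. For $\ell=p$, it follows from (T3) and Proposition 2.13. ∎

For the building blocks, we start with fundamental groups. The next lemma extends the formula of [Or] to normal varieties.

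**3.6 Lemma.** *For connected normal varieties $X$ and $Y$, the map $\pi_1^t(X\times Y)\to\pi_1^t(X)\times\pi_1^t(Y)$ is an isomorphism.*

*Proof.* Let $K$, $L$ and $M$ be the function fields of $X$, $Y$ and $X\times Y$. Their absolute Galois groups surject onto the three tame fundamental groups, by normality. Also $G_M\to G_K\times G_L$ is surjective, since $K^{\mathrm{sep}}\otimes_kL^{\mathrm{sep}}$ is a domain. This proves surjectivity.

For injectivity, let $T\to X\times Y$ be a tame torsor under a finite group $Q$, with monodromy $\rho\colon G_M\to Q$. We show that $\rho$ factors through $\pi_1^t(X)\times\pi_1^t(Y)$.

Choose alterations $X_1\subset\overline X_1$ and $Y_1\subset\overline Y_1$ as in Recollection 3.4. The pullback of $T$ to $X_1\times Y_1$ is tame along the boundary. By Abhyankar's lemma [SGA1, XIII 5.2], for some $n$ prime to $p$, it locally extends to an étale torsor after adjoining $n$-th roots of equations of the boundary components.

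Choose such equations on a finite open cover of $\overline X_1$. Let $\overline X_2$ be the normalization of $\overline X_1$ in a finite extension containing their $n$-th roots. Define $\overline Y_2$ similarly. The pullback of $T$ extends locally to an étale torsor on $\overline X_2\times\overline Y_2$, and the extensions glue by normality. By the Künneth formula for proper varieties [SGA1, X 1.7], this torsor is split by a product of finite étale covers. Hence $\rho$ factors through $G_K\times G_L$.

It follows that $\rho$ factors through a map $(\rho_1,\rho_2)\colon\pi_1(U)\times\pi_1(U')\to Q$, for some dense opens $U\subset X$ and $U'\subset Y$. For $y\in U'(k)$, the map $\rho_1$ is, up to conjugacy, the monodromy of $T$ on $U\times\{y\}$. This torsor extends to the tame torsor $T|_{X\times\{y\}}$, so $\rho_1$ factors through $\pi_1^t(X)$. The same argument applies to $\rho_2$. ∎

**3.7 Proposition.** *If $X$ and $Y$ are quotient-smooth, then $\widehat\Pi^t(X\times Y)\to\widehat\Pi^t(X)\times\widehat\Pi^t(Y)$ is an equivalence.*

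*Proof.* We may assume that $X$ and $Y$ are connected. The map is an isomorphism on $\pi_1$ by Lemma 3.6. Products of connected tame covers form a cofinal family of covers of the target, and their factors are again quotient-smooth. The $\mathbb F_\ell$-cohomology of a product of profinite spaces is the tensor product. So by Recollection 3.3(1), it suffices to show that
$$H^*_t(X,\mathbb F_\ell)\otimes H^*_t(Y,\mathbb F_\ell)\to H^*_t(X\times Y,\mathbb F_\ell)$$
is an isomorphism for all connected quotient-smooth $X$ and $Y$. For $\ell\neq p$, this is (T2) together with the étale Künneth formula [SGA4½, Finitude 1.11].

Let $\ell=p$. Recollection 3.4 gives a diagram
$$X\supset U\leftarrow\widetilde U\subset\overline X_1/G,$$
in which the inclusions are dense opens and the middle map is a finite universal homeomorphism. Choose such a diagram for $Y$ as well, ending in $\overline Y_1/H$. The product of the two diagrams has the same form, and all the varieties involved are quotient-smooth.

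Every map in these three diagrams induces an isomorphism on $H_t^*(-,\mathbb F_p)$. For the inclusions this is Corollary 3.2, and for the middle maps it is Proposition 3.5 with $Z=\varnothing$. We may therefore replace $X$ and $Y$ by the projective varieties $\overline X_1/G$ and $\overline Y_1/H$. By (T3), the claim is then the Künneth formula for the étale cohomology of proper varieties. ∎

We can now prove Theorem 0.1.

**3.8 Theorem.** *For all schemes $X$ and $Y$ of finite type over $k$, the map*
$$\widehat\Pi^t(X\times Y)\to\widehat\Pi^t(X)\times\widehat\Pi^t(Y)$$
*is an equivalence.*

*Proof.* We may assume that $X$ and $Y$ are reduced. First suppose that they are separated. For fixed $Y$, both sides take blowup squares in $X$ to pushouts. For the source, this is Proposition 3.5 applied to the product of the square with $Y$. For the target, it is Proposition 3.5 together with the universality of pushouts.

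By Recollection 3.4 and induction on $\dim X$, we reduce to quotient-smooth $X$. By symmetry, we then reduce to quotient-smooth $Y$. Proposition 3.7 treats this case.

In general, let $U_\bullet$ and $U'_\bullet$ be the Čech nerves of finite affine open covers of $X$ and $Y$. Their terms are varieties, and $U_\bullet\times U'_\bullet$ is the Čech nerve of an open cover of $X\times Y$. Since geometric realizations preserve finite products of profinite spaces,
$$\widehat\Pi^t(X\times Y)\simeq|\widehat\Pi^t(U_\bullet\times U'_\bullet)|\simeq|\widehat\Pi^t(U_\bullet)\times\widehat\Pi^t(U'_\bullet)|\simeq\widehat\Pi^t(X)\times\widehat\Pi^t(Y).\qquad∎$$

The next two corollaries complete the proof of Theorem 0.2.

**3.9 Corollary.** *For $X$ of finite type over $k$, the map $\widehat\Pi^t(X\times\mathbb A^1)\to\widehat\Pi^t(X)$ is an equivalence. In particular, it induces an isomorphism on cohomology with finite locally constant coefficients.*

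*Proof.* The affine line has no nontrivial connected tame covers, and it is $\mathbb F_\ell$-acyclic for $\ell\neq p$. By Corollary 3.2 and (T3), its tame $\mathbb F_p$-cohomology is $H^*_{\text{ét}}(\mathbb P^1,\mathbb F_p)=\mathbb F_p$. Thus $\widehat\Pi^t(\mathbb A^1)$ is contractible, and Theorem 3.8 applies. ∎

**3.10 Corollary.** *Let $X$ be a variety and $L$ a finite locally constant abelian sheaf on $(X/k)_t$. Then each $H^q_t(X,L)$ is finite.*

*Proof.* Using the Hochschild–Serre spectral sequence of a tame Galois cover, and then dévissage, we reduce to $L=\mathbb F_\ell$. For $\ell\neq p$, use (T2) and [SGA4½, Finitude 1.10].

For $\ell=p$, Proposition 3.5 and induction on dimension reduce us to connected quotient-smooth $X$. The proof of Proposition 3.7 gives
$$H^*_t(X,\mathbb F_p)\cong H^*_{\text{ét}}(\overline X_1/G,\mathbb F_p).$$
This is finite because $\overline X_1/G$ is proper. ∎

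As a last application, we obtain a realization of motivic spaces that does not complete away from $p$.

**3.11 Corollary.** *The functor $\widehat\Pi^t$ on smooth $k$-schemes extends to a colimit-preserving functor from the Morel–Voevodsky $\infty$-category $\mathrm H(k)$ to profinite spaces. It preserves finite products of compact objects.*

*Proof.* The extension exists by Nisnevich descent and Corollary 3.9. Compact objects are generated from smooth schemes by finite colimits and retracts. Products commute with these operations in each variable, both in $\mathrm H(k)$ and in profinite spaces. So the second claim follows from Theorem 3.8. ∎

## A Tame cohomology via compactifications

This appendix proves (T3). The argument is a computation of stalks of the kind carried out in [Hü]. It does not use resolution of singularities.

**A.1 Recollection.** Hübner defines the tame site of the discretely ringed adic space $\operatorname{Spa}(X,k)$ [Hü]. Its objects are the étale adic spaces over $\operatorname{Spa}(X,k)$ whose valued residue extensions are tamely ramified. Its covers are the surjective families. We use two published results.

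- For a variety $X$, the natural map $H^*_t(X,\mathbb F_p)\to H^*_t(\operatorname{Spa}(X,k),\mathbb F_p)$ is an isomorphism [HS].
- The tame cohomology of discretely ringed affinoids $\operatorname{Spa}(B,B^+)$ commutes with filtered colimits of the pairs $(B,B^+)$ [Hü].

**A.2 Proposition.** *For a variety $X$, there is a natural isomorphism of rings $H^*(\mathcal R(X))\cong H^*_t(X,\mathbb F_p)$.*

*Proof.* Let $\overline X$ be a compactification and $W\to\overline X$ an étale map. Then $\operatorname{Spa}(W\times_{\overline X}X,W)$ is étale over $\operatorname{Spa}(X,\overline X)=\operatorname{Spa}(X,k)$, with unramified residue extensions. This construction preserves covers and finite limits. It defines a morphism $c$ from the adic tame topos to the limit of the étale topoi of the $\overline X$, natural in $X$. It suffices to show that $\mathbb F_p\to Rc_*\mathbb F_p$ is an equivalence on stalks.

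Compactifications whose boundary supports a Cartier divisor are cofinal. For these, the adic spaces above are affinoid when $W$ is affine. By Recollections A.1 and 2.8, the stalk at a geometric point over $\xi$ is the tame cohomology of $\operatorname{Spa}(B,B^+)$, where
$$B^+=O_\xi^{sh},\qquad B=B^+\otimes_{O_\xi}O_{X,x}.$$
By Lemma 2.6(2), the ring $B$ is henselian local, and $B^+=B_V$ for a strictly henselian valuation ring $V$ of its residue field $K$.

Every rational open containing the point $(\mathfrak m_B,V)$ is all of $\operatorname{Spa}(B,B^+)$. In particular, this space is connected, which gives the claim in degree $0$.

Given a tame covering, choose an affinoid in one of its members that contains a point over $(\mathfrak m_B,V)$. The residue extension $K'/K$ at that point is tame. As $V$ is strictly henselian, $K'/K$ is Galois of degree prime to $p$. Let $B'$ be the corresponding finite étale local $B$-algebra, and let $V'$ be the extension of $V$ to $K'$. By Hensel's lemma, $\operatorname{Spa}(B',B'_{V'})$ maps to the chosen affinoid over $\operatorname{Spa}(B,B^+)$.

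Thus every tame covering is refined by a Galois cover of degree prime to $p$. Every class of positive degree dies on such a cover. By Hochschild–Serre, restriction to that cover is injective on $\mathbb F_p$-cohomology, so the class is zero. ∎
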